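\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis package}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\spec}{spec}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf g}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
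\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\sR}{\mathscr R}

\title{Nonlinear convective instability of gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a static spherical star which violates Schwarzschild's criterion at some radius is nonlinearly unstable for the three-dimensional non-isentropic Euler--Poisson system with a physical-vacuum free boundary. The pressure law is real analytic, with vacuum exponent in $(1,2)$. The entropy profile has finite smoothness and arbitrary size. The existence of the unstable solutions is proved, not assumed. Indeed, we show that every growing normal mode, radial or not, is the leading term of an exact classical solution that converges to the star as $t\to-\infty$. Hence linear instability implies nonlinear instability, at rates arbitrarily close to the sharp linear rate, and a convective star has families of such ancient solutions with arbitrarily many parameters. The solutions are sums of convergent exponential series. On these series the acoustic wave operator acts as a degenerate elliptic operator with a large parameter, and its inverse recovers the derivatives lost in the quasilinear terms.
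\end{abstract}

\maketitle

\section{Introduction}

An inviscid self-gravitating gas with density $\rho\ge0$, velocity $u$ and specific entropy $S$ obeys the Euler--Poisson system
\begin{equation}\label{eq:EP}
\left\{
\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\qquad \partial_tS+u\cdot\nabla S=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla P(S,\rho)+\rho\nabla V=0,\qquad V=-|x|^{-1}*\rho .
\end{aligned}
\right.
\end{equation}
The gas fills a bounded region whose boundary moves with the flow. The boundary is a \emph{physical vacuum}: the squared sound speed $P_\rho$ vanishes like the distance to it. A static star is a radial solution $(\rho_0,S_0,0)$ supported in a closed ball, with potential $V_0$. We rescale the ball to $B=\{|x|<1\}$ and write $r=|x|$, $e_r=x/r$, and
\begin{equation}\label{eq:N}
c^2=P_\rho(S_0,\rho_0),\qquad \beta=\frac{P_S(S_0,\rho_0)}{\rho_0},\qquad
\bg=\nabla V_0=g\,e_r,\qquad N^2=\frac{g\beta}{c^2}\,S_0'.
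\end{equation}
The function $N^2$ is the squared buoyancy frequency. Schwarzschild's criterion \cite{Sch} predicts that convection sets in if $N^2<0$ somewhere. For the usual sign $P_S>0$, this means that the entropy decreases outward at some radius.

For the linearized equations the prediction is a theorem. An infinitesimal displacement $\xi$ satisfies $\xi_{tt}+L\xi=0$, where $L$ is the self-adjoint operator on $Y=L^2(B,\rho_0\ud x;\R^3)$ defined by the form
\begin{equation}\label{eq:q}
\mathfrak q[v]=\int_B\rho_0\Bigl(\frac{p_v^2}{c^2}+N^2v_r^2\Bigr)\ud x-\frac1{4\pi}\int_{\R^3}|\nabla V_v|^2\ud x
\end{equation}
on its maximal domain. Here $v_r=v\cdot e_r$, $p_v=\bg\cdot v-c^2\Div v$, and $\Delta V_v=-4\pi\Div(\rho_0v)$. The largest linear growth rate is
\[
\Lambda=\sqrt{-\inf\spec L}\ \ge0 .
\]
Lebovitz \cite{Leb65,Leb66} related the sign of \eqref{eq:q} to that of $N^2$, and Makino \cite{Mak} studied self-adjoint realizations. Recently Lin, Wang and Zhu \cite{LWZ} gave a Hamiltonian index theory for the case $N^2>0$. When $N^2<0$ on a layer, they proved that $\Lambda>0$ and that linear solutions grow at rates arbitrarily close to $\Lambda$. All of these results concern the linearized system.

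To our knowledge, the nonlinear instability theorems for gaseous stars are confined to barotropic gases in radial motion. Jang \cite{Jang} treated Lane--Emden stars with $6/5<\gamma<4/3$, and Jang and Tice \cite{JT} their viscous counterpart. Lin and Wu \cite{LW} treated general barotropic laws, conditionally on the existence of a regular solution unless the law is polytropic. Convection cannot be reached in the radial class. For example, an ideal gas with $\gamma>4/3$ has no radial growing mode, whatever its entropy profile \cite{LWal}. Away from the stellar problem, nonlinear buoyancy instability is known for incompressible fluids \cite{HG} and for viscous gases in an external gravitational field \cite{Jiang}.

We prove the nonlinear statement for \eqref{eq:EP}. A solution is described by the displacement $\xi(t,x)$ of the particle whose equilibrium position is $x$. Such a solution has the mass of the star and the same distribution of entropy over that mass. Displacements are measured in the norms
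\begin{equation}\label{eq:norm}
\|f\|_{\sigma,m}=\sum_{i=0}^m\|w^if\|_{H^{\sigma+i}(B)},\qquad w=1-|x|^2,
\end{equation}
and $s$ denotes a fixed number slightly larger than $5/2$. The hypotheses are stated in Section~\ref{sec:hyp}. Package $\mathrm{(P)}$ asks for an analytic pressure law with vacuum exponent $\gamma\in(1,2)$. It includes the ideal gas, gas with radiation, and the white dwarf law. Package $\mathrm{(E)}$ asks for an entropy that is $C^4$ in $r$ inside the star and $C^{1,\eps}$ at its surface, in a weighted sense. Its smooth version is $\mathrm{(E_\infty)}$.

\begin{theorem}[Nonlinear Schwarzschild instability]\label{thm:main}
Assume $\mathrm{(P)}$ and $\mathrm{(E)}$, and suppose that $N^2(r)<0$ for some $r\in(0,1)$. Then there are $\lambda,c_0,C>0$ and $T_0\in\R$ with the following property. For every small $\delta>0$ there is a classical physical-vacuum solution of \eqref{eq:EP} on $[0,T_\delta]$, where $T_\delta=T_0+\lambda^{-1}\log(1/\delta)$, such that
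\begin{equation}\label{eq:small}
\|\xi(0)\|_{s,1}+\|\xi_t(0)\|_{s,1}\le C\delta,
\end{equation}
while at time $T_\delta$
\begin{equation}\label{eq:escape}
\inf_{y\in\R^3}\|\rho(\cdot+y)-\rho_0\|_{L^1}\ge c_0,\qquad
\inf_{v\in\R^3}\int\rho|u-v|^2\ud x\ge c_0 .
\end{equation}
The rate $\lambda$ can be chosen arbitrarily close to $\Lambda$, and $\Lambda^2\ge\sup(-N^2)$. Under $\mathrm{(E_\infty)}$ the same initial data are $O(\delta)$ in every norm $\|\cdot\|_{s,m}$ as $\delta\to0$.
\end{theorem}

Thus the data are small in strong norms, and the escape is seen in the density and in the kinetic energy, even after translations and Galilean boosts are removed.

The solutions in Theorem~\ref{thm:main} are time translates of a single solution that leaves the star at $t=-\infty$. Call $\zeta$ a \emph{growing mode of rate} $\lambda>0$ if it is a real eigenfunction of $L$ with eigenvalue $-\lambda^2$ and involves only finitely many spherical harmonics.

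\begin{theorem}[Ancient solutions]\label{thm:ancient}
Assume $\mathrm{(P)}$ and $\mathrm{(E)}$.
\begin{enumerate}[label=(\roman*)]
\item The growing modes span a dense subspace of the negative spectral subspace of $L$.
\item If $0<\lambda_0^2<\sup(-N^2)$, then for every sufficiently large $\ell$ there are $2\ell+1$ independent growing modes of spherical-harmonic degree $\ell$ with a common rate larger than $\lambda_0$.
\item Let $\xi^{\rm lin}(t)=\sum_ie^{\lambda_it}\zeta_i$ be a finite sum, where $\zeta_i$ is a growing mode of rate $\lambda_i$, and let $\lambda=\min\lambda_i$. Then \eqref{eq:EP} has a classical physical-vacuum solution on some interval $(-\infty,T]$ such that
\begin{equation}\label{eq:asym}
\|\partial_t^k(\xi-\xi^{\rm lin})(t)\|_{s,1}=O(e^{\lambda't})\qquad(t\to-\infty)
\end{equation}
for every $k\ge0$ and $\lambda'<2\lambda$. Under $\mathrm{(E_\infty)}$ this holds in every norm $\|\cdot\|_{s,m}$.
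\end{enumerate}
\end{theorem}

There is no spectral gap or nonresonance condition in (iii), and the rate need not be the largest one. Different modes of the same rate give different solutions. Hence (ii) and (iii) yield a $(2\ell+1)$-parameter family of non-radial ancient solutions for every large $\ell$. Since (i) and (iii) do not involve the sign of $N^2$, they also give the following.

\begin{theorem}[Linear instability implies nonlinear instability]\label{thm:linear}
Assume $\mathrm{(P)}$ and $\mathrm{(E)}$. If $\mathfrak q$ takes a negative value, then the conclusions of Theorem~\ref{thm:main} hold.
\end{theorem}

The usual passage from linear to nonlinear instability, due to Guo and Strauss \cite{GS} and Grenier \cite{Gre}, rests on a local existence theory and on high-order energy estimates. Such theories are available at a physical vacuum for isentropic gases \cite{CS,JM}, for self-gravitating polytropes \cite{GL}, and for non-isentropic ideal gases without gravity \cite{LL}. We know of none that covers \eqref{eq:EP} in three dimensions with a general pressure law, and we do not use one. Instead we show that the expansion
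\[
\xi=e^{\lambda t}\xi_1+e^{2\lambda t}\xi_2+\cdots,
\]
which Grenier's method truncates, converges. On the $n$th term the hyperbolic operator $\partial_t^2-c^2\Delta$ becomes the elliptic operator $n^2\lambda^2-c^2\Delta$. Its inverse gains either two powers of $n$ or two derivatives, one of them weighted by $w$. This is exactly what the nonlinear acoustic terms lose. The divergence-free part of $\xi$ gains no derivative. It needs none, because in the Lagrangian form \eqref{eq:lag} below the curl of the momentum equation contains only first spatial derivatives of the unknowns.

Several ingredients have earlier sources. Exponential series for asymptotic solutions go back to Lyapunov's first method, and reappear in the parameterization method \cite{CFL}. The cancellation in the curl is Cauchy's; Zheligovsky and Frisch \cite{ZF} used it to sum time-Taylor series for incompressible flow. That a normal derivative raises the vacuum weight by one is a basic observation of Jang and Masmoudi \cite{JM}. The test displacements for Theorem~\ref{thm:ancient}(ii) are of the classical kind used in \cite{Leb66}. Unstable manifolds have been constructed by other methods for the incompressible Euler equations in a fixed domain \cite{LZ}, and for capillary waves and a class of quasilinear equations with suitable energy estimates \cite{SZ}. The new step here is an estimate for the full compressible system that is uniform in $n$ and loses no regularity at the vacuum boundary.

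Analyticity of the pressure in the density is essential to the proof, so the $C^3$ laws of \cite{LWZ} are not all covered. We do not describe the flow after the escape time, and we do not address the stable side of the criterion.

Section~\ref{sec:hyp} contains the hypotheses and function spaces. Section~\ref{sec:lag} expands the Lagrangian equations, and Section~\ref{sec:res} inverts their linear part. Growing modes are studied in Section~\ref{sec:modes}, the series is summed in Section~\ref{sec:series}, and instability is deduced in Section~\ref{sec:inst}.

\section{Hypotheses, notation, and solution classes}\label{sec:hyp}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if both inequalities hold. Constants may depend on the star. Put $d=1-r$. Rescaling a star of radius $R$ to the unit ball replaces $P$ by $R^{-2}P$ and leaves time unchanged, so it preserves all hypotheses.

\subsection{The pressure law}

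\begin{hypothesis}[Pressure package $\mathrm{(P)}$]
The pressure is real analytic on $\R\times(0,\infty)$, and $P_\rho>0$ there. There are $\gamma\in(1,2)$ and finitely many exponents $\omega_i\ge\gamma-1$ such that, for $S$ in any compact interval $I$ and all small $\rho>0$,
\begin{equation}\label{eq:P}
P(S,\rho)=\rho^\gamma K(S,\rho^{\omega_1},\rho^{\omega_2},\dots),
\end{equation}
with $K$ real analytic and positive near $I\times\{0\}$.
\end{hypothesis}

Set $\alpha=1/(\gamma-1)>1$. The specific internal energy, enthalpy and temperature are $e=\int_0^\rho P(S,\tau)\tau^{-2}\ud\tau$, $h=e+P/\rho$ and $\Theta=e_S$. They satisfy
\begin{equation}\label{eq:thermo}
h_\rho=\frac{P_\rho}\rho,\qquad \Theta_\rho=\frac{P_S}{\rho^2},\qquad
\frac{\nabla P}\rho=\nabla h-\Theta\nabla S .
\end{equation}
Near vacuum, $h$ and $\Theta$ equal $\rho^{\gamma-1}$ times analytic functions of the arguments of $K$.

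\subsection{Equilibria and their vacuum behavior}

\begin{hypothesis}[Equilibrium packages $\mathrm{(E)}$ and $\mathrm{(E_\infty)}$]
The radial density $\rho_0\in C([0,1])\cap C^1([0,1))$ is positive on $[0,1)$ and vanishes at $r=1$. The pressure $P_0=P(S_0,\rho_0)$ satisfies $P_0'=-\rho_0g$. The entropy satisfies $S_0\in C^4([0,1))$ and $S_0'(0)=0$, and for some $\eps>0$ the function $f=S_0$ obeys
\begin{equation}\label{eq:reg}
|f^{(i)}(r)|\le C_i(1+d^{1+\eps-i})
\end{equation}
for $0\le i\le4$. This is $\mathrm{(E)}$. Package $\mathrm{(E_\infty)}$ requires in addition that $S_0$ be a smooth function of $x\in B$ and that \eqref{eq:reg} hold for all $i$.
\end{hypothesis}

No monotonicity of $\rho_0$ or $S_0$ is assumed. Decrease $\eps$ so that $\eps<1/2$, $1+\eps\le\alpha$, and $1+\eps\le\alpha\omega_i$ whenever $\alpha\omega_i\ne1$. Then fix
\[
5/2<s<5/2+\eps .
\]
Let $\sR$ be the space of radial functions $f\in C^4([0,1))$ with $f'(0)=0$ that satisfy \eqref{eq:reg} for $i\le4$, normed by the best constants. By the chain rule, $\sR$ is closed under products and under composition with $C^4$ functions.

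\begin{lemma}\label{lem:star}
The functions $\rho_0^{\gamma-1}/w$ and $a:=c^2/w$ belong to $\sR$ and have positive lower bounds. Also $\rho_0\in\sR$, and
\begin{equation}\label{eq:surface}
g(1)=2\alpha a(1).
\end{equation}
For small $|z|$,
\begin{equation}\label{eq:hexp}
h\Bigl(S_0,\frac{\rho_0}{1+z}\Bigr)=w\sum_{m\ge0}h_mz^m,\qquad
\Theta\Bigl(S_0,\frac{\rho_0}{1+z}\Bigr)=w\sum_{m\ge0}\Theta_mz^m,
\end{equation}
where $\|h_m\|_\sR+\|\Theta_m\|_\sR\le C^{m+1}$, $h_1=-a$ and $w\Theta_1=-\beta$. Under $\mathrm{(E_\infty)}$ all these functions are smooth in $B$, and the bounds extend to derivatives of any order, with constants depending on the order.
\end{lemma}

\begin{proof}
On $[0,1)$ the density is an analytic function of $(S_0,P_0)$, and $g=4\pi r\int_0^1\theta^2\rho_0(\theta r)\ud\theta$. The equation $P_0'=-\rho_0g$ therefore gives $\rho_0\in C^4([0,1))$ and $\rho_0'(0)=0$.

Near the surface put $\varpi=P_0^{1/(\alpha+1)}$ and $b_i=\alpha\omega_i\ge1$. Apply the implicit function theorem to $\Upsilon^{\alpha+1}K(S,z_1\Upsilon^{b_1},z_2\Upsilon^{b_2},\dots)=1$ near $z=0$. This gives a positive analytic function $\Upsilon(S,z)$ such that
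\[
\rho_0^{\gamma-1}=\varpi\Upsilon,\qquad
\varpi'=-\frac{g\,\Upsilon^\alpha}{\alpha+1},\qquad
\Upsilon=\Upsilon(S_0,\varpi^{b_1},\varpi^{b_2},\dots).
\]
In particular $\varpi'$ has a negative limit at $r=1$, so $\varpi\asymp d$.

Say that a function has order $k$ if it satisfies \eqref{eq:reg} for $i\le k$ near $r=1$. Then $\varpi$ has order $1$. Suppose that it has order $k\le4$. Since $(\varpi^b)^{(i)}=O(d^{b-i})$ for $i\le k$, the powers $\varpi^{b_i}$ and $\varpi^\alpha$ have order $k$. So do $\Upsilon$, $\rho_0=\varpi^\alpha\Upsilon^\alpha$, $g$, and hence $\varpi'$. Thus $\varpi$ has order $k+1$. By induction $\varpi'$ has order $4$, and so does
\[
\varpi/d=-\int_0^1\varpi'(1-\theta d)\ud\theta .
\]
This proves the assertions about $\rho_0^{\gamma-1}/w$, $a$ and $\rho_0$. At the surface $c^2/\varpi\to\gamma\Upsilon^{-\alpha}$. Hence $c^2/d\to\gamma g(1)/(\alpha+1)=g(1)/\alpha$, which is \eqref{eq:surface}.

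After division by $w$, the left sides of \eqref{eq:hexp} are holomorphic in a fixed disk $|z|<z_0$ and uniformly bounded in $\sR$. Cauchy's formula bounds the coefficients, and \eqref{eq:thermo} identifies $h_1$ and $\Theta_1$. Under $\mathrm{(E_\infty)}$ the induction does not stop. Smoothness in $B$ then follows by bootstrapping in $\nabla P_0=-\rho_0\nabla V_0$ and $\Delta V_0=4\pi\rho_0$.
\end{proof}

\begin{remark}[Examples]\label{rem:examples}
Package $\mathrm{(P)}$ holds for $P=e^S\rho^\gamma$ with $1<\gamma<2$. It holds for the white dwarf law with $\gamma=5/3$ and $\omega_1=2/3$, and for a monatomic gas with radiation with $\gamma=5/3$ and $\omega_1=1$.

Package $\mathrm{(E)}$ covers both entropy prescriptions of \cite{LWZ} when they are $C^4$. If $S_0$ is a $C^4$ function of the enclosed mass, the induction above improves $S_0$ together with $\varpi$, because the enclosed mass has one more derivative than $\rho_0$. If $S_0=f(\rho_0)$ with $f\in C^4([0,\infty))$ and $\frac{\mathrm d}{\mathrm d\rho}P(f(\rho),\rho)>0$, apply the induction to the barotropic law $P(f(\rho),\rho)$. That part of the proof needs only $K\in C^4$. It gives $\rho_0\in\sR$, and hence $S_0\in\sR$.
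\end{remark}

\subsection{Weighted spaces and angular degree}

Write $\|\cdot\|_\sigma$ for the norm of $H^\sigma=H^\sigma(B)$, and let $H^{\sigma,m}$ be the space with norm \eqref{eq:norm}. We use without proof the standard embedding, extension and interpolation theorems, regularity for the Dirichlet problem in $B$, and the product estimate
\begin{equation}\label{eq:moser}
\|f_1f_2\|_\sigma\lesssim\|f_1\|_{L^\infty}\|f_2\|_\sigma+\|f_1\|_\sigma\|f_2\|_{L^\infty};
\end{equation}
see \cite{Tay}.

\begin{lemma}\label{lem:spaces}
Let $\sigma\ge0$.
\begin{enumerate}[label=(\roman*)]
\item One has $\|f\|_{\sigma,m+1}=\|f\|_\sigma+\|wf\|_{\sigma+1,m}$ and
\[
\|f\|_{\sigma,m}\asymp\sum_{i\le m}\|w^i\nabla^if\|_\sigma,\qquad
\|f\|_{\sigma+1,m}\asymp\|f\|_{\sigma,m}+\|\nabla f\|_{\sigma,m}.
\]
The embedding $H^{\sigma+1,m}\subset H^{\sigma,m}$ is compact.
\item If $\sigma>3/2$, then $H^{\sigma,m}$ is an algebra, and
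\[
\|f_1f_2\|_{\sigma,2}\lesssim\|f_1\|_{\sigma,2}\|f_2\|_{\sigma,1}+\|f_1\|_{\sigma,1}\|f_2\|_{\sigma,2}.
\]
\item $\|f\|_{\sigma,1}^2\lesssim\|f\|_\sigma\|f\|_{\sigma+1,1}$.
\item If $f\in H^{\sigma+1}$ has zero trace, then $\|f/w\|_{\sigma,1}\lesssim\|f\|_{\sigma+1}$. For $\sigma\ge1$, $C^\infty(\overline B)$ is dense in $H^{\sigma,1}$.
\item Let $\sigma\ge1$. If $f\in H^{\sigma,m}$ and $\Delta f=\Div X$ with $X\in H^{\sigma-1,m+1}$, then $f\in H^{\sigma,m+1}$ and
\[
\|f\|_{\sigma,m+1}\lesssim\|f\|_{\sigma,m}+\|X\|_{\sigma-1,m+1}.
\]
In particular, for vector fields,
\[
\|v\|_{\sigma,m+1}\lesssim\|v\|_{\sigma,m}+\|\Div v\|_{\sigma-1,m+1}+\|\curl v\|_{\sigma-1,m+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the Leibniz rule, Rellich's theorem and the algebra property of $H^\sigma$. For (iii), interpolate $wf$ between $H^\sigma$ and $H^{\sigma+2}$.

For (iv), flatten the boundary and write $f/x_3=\int_0^1(\partial_3f)(x',\theta x_3)\ud\theta$. The dilation has norm at most $C\theta^{-1/2}$ on $H^\sigma$ of the half-space, which gives the estimate. Thus multiplication by $w$ is an isomorphism from $H^{\sigma,1}$ onto $H^{\sigma+1}\cap H^1_0$. Smooth functions with zero trace are dense in the latter space: approximate the Laplacian and solve the Dirichlet problem.

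For (v), the function $w^{m+1}f\in H^1_0$ satisfies
\[
\|\Delta(w^{m+1}f)\|_{\sigma+m-1}\lesssim\|f\|_{\sigma,m}+\|X\|_{\sigma-1,m+1},
\]
and Dirichlet regularity applies. The last assertion follows from $\Delta=\nabla\Div-\curl\curl$.
\end{proof}

\begin{lemma}\label{lem:coeff}
The space $\sR$ embeds continuously in $H^{s-1,2}$. The zero extension of $\rho_0$ lies in $H^{s-1}(\R^3)$. Moreover $\bg\in H^s(\R^3)$ and $\bg|_B\in H^{s,1}$. Under $\mathrm{(E_\infty)}$, for every $M$ the functions $a^{-1}$, $\bg$ and $wS_0'/r$ lie in $H^{s-1,M}$, and $\|h_m\|_{s-1,M}+\|\Theta_m\|_{s-1,M}\le C_M^{m+1}$.
\end{lemma}

\begin{proof}
Let $f\in\sR$. Near the center, subtract its Taylor polynomial $f(0)+\frac12f''(0)r^2$. The Cartesian derivatives of order $i\le4$ of the remainder are $O(r^{3-i})$. Hence $f\in H^4_{\rm loc}(B)$, and $s+1<4$.

Near the surface, $(w^if)^{(i+2)}=O(d^{\eps-1})$ for $i\le2$. Define $p\in(1,2)$ by $1/p=7/2-s$. Then $d^{\eps-1}\in L^p(0,1)$, and in one dimension
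\begin{equation}\label{eq:1d}
W^{k,p}\subset H^{s-3+k}\qquad(k\ge1).
\end{equation}
Thus $w^if\in H^{s-1+i}$. Since $\rho_0(1)=\rho_0'(1)=0$, the zero extension of $\rho_0$ is $W^{2,p}$ in $r$ near the surface, so it lies in $H^{s-1}(\R^3)$. Hence $\bg\in H^s(\R^3)$, and Lemma~\ref{lem:spaces}(v) applies to $\Delta\bg=4\pi\nabla\rho_0$. Under $\mathrm{(E_\infty)}$ the same argument works for every $i$.
\end{proof}

The group $SO(3)$ acts on functions by $f\mapsto f\circ Q^{-1}$ and on vector fields by $v\mapsto Qv\circ Q^{-1}$. Averaging this action against $\sum_{i\le\ell}(2i+1)\chi_i$, where $\chi_i$ are the irreducible characters, defines a bounded projection $\mathsf P_\ell$ on each of our spaces. The elements of its range have \emph{degree at most} $\ell$. The rotation generators $\Omega=x\times\nabla$ can be moved onto the averaging kernel. Hence $\Omega$ is bounded on the scalar functions in $\mathsf P_\ell H^{\sigma,m}$, with a norm that grows at most polynomially in $\ell$. By the Clebsch--Gordan rule, an equivariant multilinear map sends arguments of degrees at most $\ell_1,\dots,\ell_m$ to an element of degree at most $\sum\ell_i$.

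\subsection{Regular solutions}

For a displacement $\xi$ put $\eta=x+\xi$ and
\[
\Phi(\xi)(x)=-\int_B\frac{\rho_0(y)}{|\eta(x)-\eta(y)|}\ud y .
\]
Repeated component indices are summed.

\begin{definition}\label{def:sol}
A \emph{regular solution} is a smooth curve $t\mapsto(\xi,j)\in H^{s,1}\times H^{s-1,2}$ with $\|\nabla\xi\|_{L^\infty}<1$ that satisfies
\begin{equation}\label{eq:lag}
\left\{
\begin{aligned}
&\xi_{tt}+\xi^k_{tt}\nabla\xi^k+\nabla\Bigl[h\Bigl(S_0,\frac{\rho_0}{1+j}\Bigr)+\Phi(\xi)\Bigr]
-\Theta\Bigl(S_0,\frac{\rho_0}{1+j}\Bigr)\nabla S_0=0,\\
&1+j=\det(I+\nabla\xi).
\end{aligned}
\right.
\end{equation}
\end{definition}

Since $s>5/2$, the map $\eta(t)$ is a $C^1$ diffeomorphism of $\overline B$ onto its image. Define
\[
\rho\circ\eta=\frac{\rho_0}{1+j},\qquad S\circ\eta=S_0,\qquad u\circ\eta=\xi_t,
\]
and set $\rho=0$ outside $\eta(t,B)$. The functions $j$ and $w\nabla j$ are continuous on $\overline B$. By Lemma~\ref{lem:star}, the functions $u$, $S$ and $\rho^{\gamma-1}$ are therefore $C^1$ up to the moving boundary, and $P_\rho\asymp\rho^{\gamma-1}$ is comparable to the distance from that boundary. The mass and entropy equations hold by construction. By \eqref{eq:thermo}, the first equation in \eqref{eq:lag} is the momentum equation divided by $\rho$, composed with $\eta$, and multiplied by the transposed Jacobian matrix of $\eta$. A regular solution is thus a classical physical-vacuum solution of \eqref{eq:EP}. All solutions constructed below are regular.

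\section{Lagrangian expansion of the nonlinear equations}\label{sec:lag}

From now on $\mathrm{(P)}$ and $\mathrm{(E)}$ are in force. A map between Banach spaces is called analytic near $0$ if it is the sum of a series of symmetric $m$-linear maps with norms at most $C^{m+1}$. This property is preserved by composition and by Neumann series.

\subsection{The gravitational potential}

Let $\mathbb Q=\nabla\Delta^{-1}\Div$ be the orthogonal projection onto gradients in $L^2(\R^3)$. It is bounded on every $H^\sigma(\R^3)$. The potential $V_v\in L^6(\R^3)$ in \eqref{eq:q} is defined by $\nabla V_v=-4\pi\mathbb Q(\rho_0v)$, with $\rho_0v$ extended by zero.

\begin{lemma}\label{lem:gravity}
The map $\Phi:H^{s,1}\to H^{s,1}$ is analytic near $0$:
\[
\Phi(\xi)=V_0+\sum_{m\ge1}\Phi_m(\xi,\dots,\xi).
\]
The maps $\Phi_m$ are rotation equivariant, and
\begin{equation}\label{eq:Phi1}
\Phi_1\xi=\bg\cdot\xi+V_\xi,\qquad \|V_\xi\|_{s,1}\lesssim\|\xi\|_{s-1,1}.
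\end{equation}
\end{lemma}

\begin{proof}
Extend $\xi$ by a bounded linear operator to a field in $H^s(\R^3)$ supported in $|x|\le2$. For small $\xi$, the map $\eta$ is then a $C^1$ diffeomorphism of $\R^3$. Let $F$ be its Jacobian matrix and put $G=(\det F)F^{-1}F^{-\mathsf T}$. The matrix $G-I$ depends analytically on $\xi$, with values in the algebra $H^{s-1}(\R^3)$. Its restriction to $B$ is analytic with values in $H^{s-1,1}$.

Let $V$ be the potential of the displaced density, and let $\phi=V\circ\eta$. Then $\phi|_B=\Phi(\xi)$, $\nabla\phi\in L^2(\R^3)$, and
\begin{equation}\label{eq:poisson}
\Div(G\nabla\phi)=4\pi\rho_0\quad\text{in }\R^3 .
\end{equation}
Hence $\nabla\phi+\mathbb Q[(G-I)\nabla\phi]=\bg$. The Neumann series for this equation converges both in $L^2(\R^3)$ and in $H^{s-1}(\R^3)$. Since $\|\phi\|_{L^6}\lesssim\|\nabla\phi\|_{L^2}$, the map $\Phi$ is analytic with values in $H^s(B)$.

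To gain the weighted derivative, note that in $B$
\[
G^{ik}\partial_i\partial_k(w\phi)=4\pi w\rho_0-(w\partial_iG^{ik})\partial_k\phi+2G^{ik}\partial_iw\,\partial_k\phi+\phi\,G^{ik}\partial_i\partial_kw .
\]
The right side is analytic with values in $H^{s-1}$. The operator $G^{ik}\partial_i\partial_k$ is a small analytic perturbation of $\Delta$, both from $H^2\cap H^1_0$ to $L^2$ and from $H^{s+1}\cap H^1_0$ to $H^{s-1}$. A second Neumann series shows that $w\phi$ is analytic with values in $H^{s+1}$.

The maps $\Phi_m$ are equivariant because $\Phi$ is. Differentiation under the integral sign gives the formula for $\Phi_1$. By Lemma~\ref{lem:coeff}, $\|\rho_0\xi\|_{H^{s-1}(\R^3)}\lesssim\|\xi\|_{s-1}$, and so $\|V_\xi\|_s\lesssim\|\xi\|_{s-1}$. Lemma~\ref{lem:spaces}(v) with $X=-4\pi\rho_0\xi$ completes the proof of \eqref{eq:Phi1}.
\end{proof}

\subsection{The entropy force}

The gradient $\nabla S_0$ need not lie in $H^{s-1}$. It will only multiply functions that vanish at the surface.

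\begin{lemma}\label{lem:entropy}
For functions $\tau$ with zero trace,
\[
\|\tau\nabla S_0\|_{s-1,m}\lesssim\|\tau\|_{s-1,m}\quad(m=0,1),\qquad
\|\nabla\tau\times\nabla S_0\|_{s-1,1}\lesssim\|\tau\|_{s,1}.
\]
For each $\ell$, the maps $\tau\mapsto\tau\nabla S_0$ and $\tau\mapsto\nabla\tau\times\nabla S_0$ are compact from $\mathsf P_\ell(H^{s,1}\cap H^1_0)$ to $H^{s-1,1}$.
\end{lemma}

\begin{proof}
Use a radial cutoff to write $S_0=S_1+S_2$, where $S_1\in H^4$ has compact support in $B$ and $S_2$ vanishes near the center. The estimates for $S_1$ follow from the algebra property. Write $\nabla S_2=\mathsf m(r)x$, so that
\begin{equation}\label{eq:baroclinic}
\nabla\tau\times\nabla S_2=-\mathsf m\,\Omega\tau .
\end{equation}

Let $\mathsf n$ be either $\mathsf m$ or $w\mathsf m'$. By \eqref{eq:reg}, $|\mathsf n^{(i)}|\lesssim1+d^{\eps-i}$ for $i\le2$. By \eqref{eq:1d}, both $\mathsf n$ and $w\mathsf n'$ lie in $H^{s-2}(0,1)$, which is an algebra because $s-2>1/2$. On a spherical shell,
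\[
H^{s-2}=L^2(\mathbb S^2;H^{s-2}_r)\cap L^2_r(H^{s-2}(\mathbb S^2)).
\]
So these two radial functions are multipliers of $H^{s-2}(B)$. For $\tau$ with zero trace, the identity $\nabla(\mathsf n\tau)=\mathsf n\nabla\tau+(w\nabla\mathsf n)\,\tau/w$ and Lemma~\ref{lem:spaces}(iv) now give $\|\mathsf n\tau\|_{s-1}\lesssim\|\tau\|_{s-1}$. Apply this to the two terms of
\[
w\nabla(\mathsf m\tau)=\mathsf m\,w\nabla\tau+w\mathsf m'\,\tau e_r ,
\]
noting that $w\nabla\tau$ has zero trace. We obtain $\|\mathsf m\tau\|_{s-1,1}\lesssim\|\tau\|_{s-1,1}$. Since $\Omega\tau$ also has zero trace, the estimates for $S_2$ follow.

On $\mathsf P_\ell H^{s,1}$, the identity and $\Omega$ are compact into $H^{s-1,1}$. This proves compactness for $S_2$. It also does so for any smooth radial function, since \eqref{eq:baroclinic} then holds with a smooth $\mathsf m$. Finally, $S_1$ is a limit of such functions in $H^4$, and the corresponding operators converge in norm.
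\end{proof}

\subsection{The linear part and the multilinear estimates}

We treat $U=(\xi,j)$ as the unknown and set
\[
\cX=H^{s,1}\times H^{s-1,2},\qquad
\cY=\{f\in H^{s-1,1}:\curl f\in H^{s-1,1}\}\times H^{s-1,1}.
\]
In each product the first factor consists of vector fields and the second of scalars. For $\mu\ge1$ define
\begin{align*}
|\xi|_\mu&=\|\xi\|_{s,1}+\mu\|\xi\|_{s-1,1}+\mu^2\|\xi\|_{s-1},\\
[j]_\mu&=\|j\|_{s-1,1}+\mu^{-1}\|j\|_{s-1,2},\\
\langle f\rangle_\mu&=\|f\|_{s-1}+\mu^{-1}\|f\|_{s-1,1}+\mu^{-2}\|\curl f\|_{s-1,1}.
\end{align*}
Let $\cX_\mu$ and $\cY_\mu$ be the spaces $\cX$ and $\cY$ with the norms
\[
\|(\xi,j)\|_{\cX_\mu}=|\xi|_\mu+[j]_\mu,\qquad
\|(f,\varphi)\|_{\cY_\mu}=\langle f\rangle_\mu+\|\varphi\|_{s-1,1}.
\]
By Lemma~\ref{lem:spaces}(iii), the middle term of $|\xi|_\mu$ is controlled by the other two. Note also that
\begin{equation}\label{eq:gain}
\langle\xi\rangle_\mu\lesssim\mu^{-2}|\xi|_\mu .
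\end{equation}

Write $\det(I+\nabla\xi)=1+\Div\xi+Q_2(\xi,\xi)+Q_3(\xi,\xi,\xi)$, with $Q_2,Q_3$ symmetric and multilinear, and put $Q_m=0$ for $m\ge4$. Subtract the hydrostatic equation from \eqref{eq:lag}. For $U$ small in $\cX$, the system becomes
\begin{equation}\label{eq:system}
\cL(\partial_t)U=-(\xi^k_{tt}\nabla\xi^k,\,0)+\sum_{m\ge2}\cN_m(U,\dots,U).
\end{equation}
The linear part is
\begin{equation}\label{eq:pencil}
\cL(\mu)U=\bigl(\mu^2\xi+\nabla(\bg\cdot\xi-c^2j+V_\xi)+\beta j\nabla S_0,\ \ j-\Div\xi\bigr).
\end{equation}
With $\mathsf j=j_1\cdots j_m$, the nonlinear terms are
\[
\cN_m(U_1,\dots,U_m)=\Bigl(w\Theta_m\mathsf j\,\nabla S_0-\nabla\bigl[wh_m\mathsf j+\Phi_m(\xi_1,\dots,\xi_m)\bigr],\ \ Q_m(\xi_1,\dots,\xi_m)\Bigr).
\]
The preceding lemmas show that $\cL(\mu):\cX\to\cY$ is bounded. All these maps are rotation equivariant.

\begin{proposition}\label{prop:multi}
If $n=n_1+\dots+n_m$ with $m\ge2$ and $n_i\ge1$, then
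\begin{equation}\label{eq:multi}
\|\cN_m(U_1,\dots,U_m)\|_{\cY_n}\le C^m\prod_i\|U_i\|_{\cX_{n_i}}.
\end{equation}
If $n=n_1+n_2$, then
\begin{equation}\label{eq:inertia}
n_1^2\,\langle\xi_1^k\nabla\xi_2^k\rangle_n\le C|\xi_1|_{n_1}|\xi_2|_{n_2}.
\end{equation}
The constant $C$ is independent of $m$ and of the $n_i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:spaces}(ii), $[j_1j_2]_n\le C[j_1]_n[j_2]_n$. Also $[j]_n$ decreases with $n$. So if $\vartheta$ is $h_m\mathsf j$ or $\Theta_m\mathsf j$, then $[\vartheta]_n\le C^m\prod[j_i]_{n_i}$. A gradient has no curl, and hence
\[
\langle\nabla(w\vartheta)\rangle_n\lesssim\|w\vartheta\|_s+n^{-1}\|w\vartheta\|_{s,1}\le[\vartheta]_n .
\]
Lemma~\ref{lem:entropy} gives $\langle w\vartheta\nabla S_0\rangle_n\lesssim[\vartheta]_n$. The terms $\nabla\Phi_m$ and $Q_m$ are bounded in $H^{s-1,1}$ by $C^m\prod\|\xi_i\|_{s,1}$. This proves \eqref{eq:multi}.

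For \eqref{eq:inertia}, use $\curl(\xi_1^k\nabla\xi_2^k)=\nabla\xi_1^k\times\nabla\xi_2^k$. It gives
\[
\langle\xi_1^k\nabla\xi_2^k\rangle_n\lesssim\bigl(\|\xi_1\|_{s-1}+n^{-1}\|\xi_1\|_{s-1,1}+n^{-2}\|\xi_1\|_{s,1}\bigr)\|\xi_2\|_{s,1},
\]
and the bracket is at most $n_1^{-2}|\xi_1|_{n_1}$.
\end{proof}

\section{Resolvent estimates at the physical vacuum}\label{sec:res}

We show that $\cL(\mu):\cX_\mu\to\cY_\mu$ has a uniformly bounded inverse for large real $\mu$. The problem reduces to a scalar degenerate equation, which we first solve for an explicit model.

\subsection{A model operator on the ball}

Put $D=x\cdot\nabla$ and $\cA_\alpha=w\Delta-2\alpha D$. For $\nu\ge1$ write
\[
E_\sigma(\psi)=\nu\|\psi\|_\sigma+\|\psi\|_{\sigma+1,1}.
\]
In the next lemma $\alpha$ is a free parameter.

\begin{lemma}\label{lem:model}
Let $\alpha>1$ and $\sigma\ge0$. For all large $\nu$, the map $\nu-\cA_\alpha:H^{\sigma+1,1}\to H^\sigma$ is an isomorphism, and
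\begin{equation}\label{eq:model}
E_\sigma(\psi)\le C\|(\nu-\cA_\alpha)\psi\|_\sigma
\end{equation}
with $C$ independent of $\nu$.
\end{lemma}

\begin{proof}
Let $\psi\in C^\infty(\overline B)$ be real, and put $f=(\nu-\cA_\alpha)\psi$. We use the identities
\begin{equation}\label{eq:polar}
|\nabla\psi|^2=w|\nabla\psi|^2+|D\psi|^2+|\Omega\psi|^2,\qquad
\Delta=w\Delta+D^2+D+\Omega\cdot\Omega .
\end{equation}

\emph{The case $\sigma=0$.} Integration by parts gives
\begin{align*}
-\int_B\psi\,\cA_\alpha\psi&=\int_Bw|\nabla\psi|^2+(\alpha-1)\Bigl(\int_{\partial B}\psi^2-3\int_B\psi^2\Bigr),\\
-\int_BwD\psi\,\Delta\psi&=\int_B\Bigl(|\Omega\psi|^2-|D\psi|^2-\tfrac12w|\nabla\psi|^2\Bigr).
\end{align*}
Expanding the square, we obtain
\begin{align*}
\|f\|_0^2\ge{}&\bigl(\nu^2-6(\alpha-1)\nu\bigr)\|\psi\|_0^2+2(\nu-\alpha)\int_Bw|\nabla\psi|^2\\
&+\|w\Delta\psi\|_0^2+4\alpha(\alpha-1)\|D\psi\|_0^2+4\alpha\|\Omega\psi\|_0^2 .
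\end{align*}
For large $\nu$, this and \eqref{eq:polar} bound $\nu\|\psi\|_0+\|\psi\|_1+\|w\Delta\psi\|_0$ by $C\|f\|_0$. Since $\|w\psi\|_2\lesssim\|\Delta(w\psi)\|_0$, estimate \eqref{eq:model} follows.

\emph{Integer $\sigma$.} Assume \eqref{eq:model} for $\sigma=k$ and every $\alpha>1$. Using $D\cA_\alpha=\cA_\alpha D-2\Delta$ and \eqref{eq:polar}, we find
\begin{align*}
(\nu-\cA_\alpha)\Omega\psi&=\Omega f,\\
(\nu-\cA_{\alpha+1})D\psi&=Df-2(w\Delta+D+\Omega\cdot\Omega)\psi,\\
(\nu-\cA_\alpha)\partial_i\psi&=\partial_if-2x_i\Delta\psi-2\alpha\partial_i\psi .
\end{align*}
The induction hypothesis and the first equation bound $E_k(\psi)+E_k(\Omega\psi)$ by $C\|f\|_{k+1}$. This controls the right side of the second equation in $H^k$, and hence $E_k(D\psi)$. By \eqref{eq:polar}, $\|\Delta\psi\|_k\lesssim E_k(\psi)+E_k(\Omega\psi)+E_k(D\psi)$. The third equation then bounds $E_k(\partial_i\psi)$. Lemma~\ref{lem:spaces}(i) gives \eqref{eq:model} for $\sigma=k+1$.

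\emph{Solvability.} By Lemma~\ref{lem:spaces}(iv), the estimate extends to $H^{k+1,1}$. So the operator is injective and has closed range. It maps the polynomials of degree at most $n$ into themselves, and therefore onto themselves. Its range is thus dense in $H^k$, and it is an isomorphism.

For noninteger $\sigma$, let $R_\nu$ be the inverse. Interpolate the uniform bounds for $\nu R_\nu:H^k\to H^k$, $R_\nu:H^k\to H^{k+1}$ and $wR_\nu:H^k\to H^{k+2}$ between consecutive integers.
\end{proof}

\subsection{The acoustic operator}

We return to $\alpha=1/(\gamma-1)$.

\begin{lemma}\label{lem:acoustic}
For all large $\nu$, the map $\nu-c^2\Delta+\bg\cdot\nabla:H^{s+1,1}\to H^s$ is an isomorphism. If it sends $\psi$ to $f$, then
\[
\nu\|\psi\|_s+\nu^{1/2}\|\psi\|_{s,1}+\|\psi\|_{s+1,1}\le C\|f\|_s
\]
with $C$ independent of $\nu$.
\end{lemma}

\begin{proof}
Let $a_*=a(1)$. By \eqref{eq:surface} and Lemma~\ref{lem:spaces}(iv), $\bg=2\alpha a_*x+w\mathbf e$ with $\mathbf e\in H^{s-1,1}$. For $0\le\theta\le1$ put
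\[
a_\theta=a_*+\theta(a-a_*),\qquad
\cA^\theta=a_\theta w\Delta-2\alpha a_*D-\theta w\,\mathbf e\cdot\nabla .
\]
Then $\cA^0=a_*\cA_\alpha$ and $\cA^1=c^2\Delta-\bg\cdot\nabla$. By the method of continuity and Lemma~\ref{lem:spaces}(iii), it suffices to prove $E_s(\psi)\lesssim\|f\|_s$ for $f=(\nu-\cA^\theta)\psi$, uniformly in $\theta$ and large $\nu$.

Fix $\delta>0$. Choose a finite smooth partition of unity $\{\chi_i\}$ on $\overline B$, smooth cutoffs $0\le\tilde\chi_i\le1$ equal to one on $\operatorname{supp}\chi_i$, and points $x_i$ with $|a-a(x_i)|\le\delta$ on $\operatorname{supp}\tilde\chi_i$. Take $x_i\in\partial B$ whenever $\operatorname{supp}\chi_i$ meets $\partial B$. Put $a_i=a_\theta(x_i)$, $\psi_i=\chi_i\psi$ and $u_i=\tilde\chi_i(a-a(x_i))$. Then
\[
(\nu-a_i\cA_\alpha)\psi_i=\chi_if+\theta u_iw\Delta\psi_i+R_i,
\]
where
\[
R_i=-[\cA^\theta,\chi_i]\psi+2\alpha(a_i-a_*)D\psi_i-\theta w\,\mathbf e\cdot\nabla\psi_i .
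\]
The middle term of $R_i$ either vanishes or has compact support in $B$. In the other two terms, each derivative of $\psi$ has a coefficient in $wH^{s-1,1}$, and $\psi$ itself has a coefficient in $H^s$. Thus $\|R_i\|_s\le C_\delta\|\psi\|_{s,1}$.

Write $u_i=u'+u''$ with $u'$ smooth and $\|u''\|_{s-1,1}\le\delta$. Then $\|u'\|_{L^\infty}\le C\delta$. Use the algebra property of $H^{s-1,1}$ for $u''$, and \eqref{eq:moser} for $u'$. Since $\|w\Delta\psi_i\|_{L^\infty}\lesssim\|\psi_i\|_{s,1}$, we get
\[
\|u_iw\Delta\psi_i\|_s\le C\delta\|\psi_i\|_{s+1,1}+C_\delta\|\psi\|_{s,1},
\]
with $C$ independent of $\delta$.

The numbers $a_i$ lie in a fixed compact subset of $(0,\infty)$. Apply Lemma~\ref{lem:model} to $\psi_i$, and fix $\delta$ so small that the term $C\delta\|\psi_i\|_{s+1,1}$ is absorbed. Summing over $i$ gives $E_s(\psi)\lesssim\|f\|_s+\|\psi\|_{s,1}$. The last term is at most $C\nu^{-1/2}E_s(\psi)$ and is absorbed for large $\nu$.
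\end{proof}

\subsection{The full system}

Let $\mathbb P$ be the orthogonal projection of $L^2(B)$ onto divergence-free fields tangent to $\partial B$. Its kernel consists of gradients. We use two classical facts \cite{Tay}: $\mathbb P$ is bounded on $H^{s-1}$, and $\|\mathbb Pf\|_s\lesssim\|f\|_{s-1}+\|\curl f\|_{s-1}$. With Lemma~\ref{lem:spaces}(v) they give
\begin{equation}\label{eq:leray}
\|\mathbb Pf\|_{s,1}\lesssim\|f\|_{s-1}+\|\curl f\|_{s-1,1}.
\end{equation}
The spaces are complexified when $\mu$ is complex.

\begin{proposition}\label{prop:res}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There are $\mu_*\ge1$ and $C$ such that, for real $\mu\ge\mu_*$, the map $\cL(\mu):\cX\to\cY$ is an isomorphism and
\[
\|U\|_{\cX_\mu}\le C\|\cL(\mu)U\|_{\cY_\mu}.
\]
\item For every $\ell$ and $\mu\in\mathbb C\setminus\{0\}$, the map $\cL(\mu):\mathsf P_\ell\cX\to\mathsf P_\ell\cY$ is Fredholm. Its inverse is a meromorphic function of $\mu\in\mathbb C\setminus\{0\}$.
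\end{enumerate}
\end{proposition}

\begin{proof}
Split $\cL(\mu)=\cL_0(\mu)+\mathcal K$, where $\mathcal KU=(\nabla V_\xi+\beta j\nabla S_0,\,0)$.

\emph{The principal part.} We solve $\cL_0(\mu)U=(f,\varphi)$ for large $\mu$. Write $f=\mu^2v+\nabla q$, where $\mu^2v=\mathbb Pf$ and $q$ has mean zero. By \eqref{eq:leray} and Lemma~\ref{lem:spaces}(i),(iii),
\begin{equation}\label{eq:helm}
|v|_\mu+\|q\|_s+\mu^{-1}\|q\|_{s,1}\lesssim\langle f\rangle_\mu .
\end{equation}
The system is equivalent to
\begin{equation}\label{eq:reduce}
\xi=v+\nabla\psi,\qquad j=\Delta\psi+\varphi,\qquad c^2j=\mu^2\psi+\bg\cdot\xi-q,
\end{equation}
for a scalar $\psi\in H^{s+1,1}$. Eliminating $\xi$ and $j$ leaves
\[
(\mu^2-c^2\Delta+\bg\cdot\nabla)\psi=q+c^2\varphi-\bg\cdot v .
\]
The right side is bounded in $H^s$ by $C\|(f,\varphi)\|_{\cY_\mu}$. Lemma~\ref{lem:acoustic} gives a unique $\psi$. The first two formulas in \eqref{eq:reduce} then bound $|\xi|_\mu+\|j\|_{s-1,1}$. The third gives $w\,aj\in H^{s,1}$. Since $a^{-1}\in H^{s-1,2}$, it follows that $j\in H^{s-1,2}$ and
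\[
\mu^{-1}\|j\|_{s-1,2}\lesssim\|j\|_{s-1}+\mu\|\psi\|_{s,1}+\|\xi\|_{s,1}+\mu^{-1}\|q\|_{s,1}\lesssim\|(f,\varphi)\|_{\cY_\mu}.
\]
Thus (i) holds for $\cL_0$.

\emph{Proof of (i).} By Lemmas~\ref{lem:gravity} and~\ref{lem:entropy},
\[
\|\mathcal KU\|_{\cY_\mu}\lesssim\|\xi\|_{s-1,1}+\|wj\|_{s-1}+\mu^{-1}\|j\|_{s-1,1}+\mu^{-2}\|j\|_{s-1,2}.
\]
Moreover $\|wj\|_{s-1}\lesssim\|\xi\|_{s-1,1}+\|j-\Div\xi\|_{s-1}$. Hence
\[
\|\mathcal KU\|_{\cY_\mu}\lesssim\mu^{-1}\|U\|_{\cX_\mu}+\|j-\Div\xi\|_{s-1}.
\]
For every $\theta\in[0,1]$, the second component of $(\cL_0(\mu)+\theta\mathcal K)U$ is $j-\Div\xi$. So for large $\mu$ we have $\|U\|_{\cX_\mu}\lesssim\|(\cL_0(\mu)+\theta\mathcal K)U\|_{\cY_\mu}$, uniformly in $\theta$. The method of continuity proves (i).

\emph{Proof of (ii).} For $\mu\ne0$, the map
\[
\mathcal M(f,\varphi)=\bigl((\mu/\mu_*)^2\mathbb Pf+(1-\mathbb P)f,\ \varphi\bigr)
\]
is an automorphism of $\cY$, by \eqref{eq:leray}. One has
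\[
\cL_0(\mu)U-\mathcal M\cL_0(\mu_*)U=\bigl((\mu^2-\mu_*^2)(1-\mathbb P)\xi,\ 0\bigr).
\]
The field $(1-\mathbb P)\xi$ is curl free and bounded in $H^{s,1}$, so this difference is a compact operator into $\cY$. The operator $\mathcal K$ is compact on $\mathsf P_\ell\cX$, by \eqref{eq:Phi1} and Lemma~\ref{lem:entropy}. All these operators commute with $\mathsf P_\ell$. Hence the restriction of $\cL(\mu)$ is an isomorphism plus a compact operator.

Finally, a holomorphic family of Fredholm operators on a connected open set which is invertible at one point has a meromorphic inverse \cite[Appendix~C]{DZ}. By (i) our family is invertible at $\mu_*$.
\end{proof}

\section{Growing modes}\label{sec:modes}

\subsection{The velocity form}

Put $\bA=-(\beta/c^2)\nabla S_0$. This radial field is bounded by Lemma~\ref{lem:star}. The hydrostatic equation gives
\begin{equation}\label{eq:A}
\bA=\frac{\nabla\rho_0}{\rho_0}+\frac{\bg}{c^2},\qquad N^2=-\bg\cdot\bA,\qquad
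\Div(\rho_0v)=\rho_0\Bigl(\bA\cdot v-\frac{p_v}{c^2}\Bigr).
\end{equation}
The domain of \eqref{eq:q} is
\[
\cV=\Bigl\{v\in Y:\Div v\in L^2_{\rm loc}(B),\ \int_B\rho_0c^{-2}p_v^2\ud x<\infty\Bigr\}.
\]
The first term of $\mathfrak q$ is a densely defined closed form on $\cV$, because the divergence is continuous on distributions. The other two terms are bounded on $Y$. Hence $\mathfrak q$ defines a self-adjoint operator $L$, which is bounded below and commutes with rotations. Eliminating $p_v$ by \eqref{eq:A} shows that, when $\rho_0'<0$, the form and its domain are those of \cite[Section~8]{LWZ}.

\begin{lemma}\label{lem:consistent}
If $(\xi,\Div\xi)\in\cX$, then $\xi\in D(L)$ and $\cL(\mu)(\xi,\Div\xi)=((\mu^2+L)\xi,0)$. Moreover,
\begin{equation}\label{eq:euler}
\rho_0L\xi=\nabla(\rho_0p_\xi)-\bg\Div(\rho_0\xi)+\rho_0\nabla V_\xi .
\end{equation}
Constant fields belong to $\Ker L$.
\end{lemma}

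\begin{proof}
We have $p_\xi\in H^s\subset C^1(\overline B)$ and $\rho_0c^{-2}\asymp d^{\alpha-1}$, so $\xi\in\cV$. The first component of $\cL(0)(\xi,\Div\xi)$ is
\[
f=\nabla p_\xi+(p_\xi-\bg\cdot\xi)\bA+\nabla V_\xi\in Y .
\]
Let $v\in\cV$. Then $\Div(\rho_0v)\in L^1(B)$ by \eqref{eq:A}. Integrate by parts with a cutoff at distance $\delta$ from $\partial B$. The error is $O(\delta^{(\alpha-1)/2}\|v\|_Y)$ and tends to zero. Therefore
\[
\int_B\rho_0v\cdot\nabla p_\xi\ud x=\int_B\rho_0p_\xi\Bigl(\frac{p_v}{c^2}-\bA\cdot v\Bigr)\ud x .
\]
Also $-(\bg\cdot\xi)(\bA\cdot v)=N^2\xi_rv_r$ and $\int\rho_0v\cdot\nabla V_\xi=-\frac1{4\pi}\int\nabla V_v\cdot\nabla V_\xi$. Thus $(f,v)_Y=\mathfrak q[\xi,v]$, which means $L\xi=f$. Formula \eqref{eq:euler} follows from \eqref{eq:A}. For constant $\xi$ one has $\Phi(\xi)=V_0$, so $\Phi_1\xi=0$ and $f=0$.
\end{proof}

\subsection{Regularity and completeness}

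\begin{proposition}\label{prop:modes}
For each $\ell$, the negative spectrum of $L$ on $\mathsf P_\ell Y$ consists of isolated eigenvalues of finite multiplicity. Every growing mode $\zeta$ of rate $\lambda$ satisfies $(\zeta,\Div\zeta)\in\cX$ and $\cL(\lambda)(\zeta,\Div\zeta)=0$.
\end{proposition}

\begin{proof}
Let $f\in\mathsf P_\ell C^\infty(\overline B;\R^3)$. By Proposition~\ref{prop:res}(ii), the function $\nu\mapsto\cL(\sqrt\nu)^{-1}(f,0)\in\mathsf P_\ell\cX$ is meromorphic for $\operatorname{Re}\nu>0$. Its poles lie in a discrete set $\Sigma$ that does not depend on $f$. For nonreal $\nu\notin\Sigma$, its first component is $(\nu+L)^{-1}f$, by Lemma~\ref{lem:consistent}. Stone's formula shows that the spectral measure of $f$ vanishes on $(-\infty,0)\setminus(-\Sigma)$. Such $f$ are dense in $\mathsf P_\ell Y$. Hence the negative spectrum on this subspace lies in $-\Sigma$ and consists of isolated eigenvalues.

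Let $-\lambda^2$ be one of them. The eigenprojection of $f$ is the residue of $(\nu+L)^{-1}f$ at $\lambda^2$. It is therefore the first component of an element $(\zeta,j)\in\mathsf P_\ell\cX$ with $j=\Div\zeta$. By Lemma~\ref{lem:consistent}, this element lies in the finite-dimensional kernel of $\cL(\lambda)$ on $\mathsf P_\ell\cX$. By density, the whole eigenspace consists of first components of elements of that kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ancient}(i) and (ii)]
Part (i) follows from Proposition~\ref{prop:modes}, since $\mathsf P_\ell\to I$ strongly on $Y$.

For (ii), choose $\lambda_1>\lambda_0$ and an open interval $I\Subset(0,1)$ on which $N^2\le-\lambda_1^2$. Let $0\ne\chi\in C_c^\infty(I)$, and let $Y_\ell$ be a real normalized spherical harmonic of degree $\ell$. The field
\[
W=\frac{\ell(\ell+1)\chi(r)}{r^2}\,Y_\ell\,e_r+\frac{\chi'(r)}r\,\nabla_{\mathbb S^2}Y_\ell
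\]
is divergence free. Let $\mathsf b>0$ be a radial solution of $\nabla\mathsf b=\mathsf b\bA$, and put $v=\mathsf bW/\rho_0$. Then $p_v=0$ by \eqref{eq:A}, so
\[
\mathfrak q[v]\le-\lambda_1^2\int_B\rho_0v_r^2\ud x .
\]
The radial part of $v$ has $Y$-norm comparable to $\ell^2$, and the tangential part has norm $O(\ell)$. Hence $\mathfrak q[v]<-\lambda_0^2\|v\|_Y^2$ for large $\ell$.

The subspace $(\mathsf P_\ell-\mathsf P_{\ell-1})Y$ contains $v$ and reduces $L$. By Proposition~\ref{prop:modes}, $L$ has an eigenvalue below $-\lambda_0^2$ there. The eigenspace is rotation invariant, so its dimension is at least $2\ell+1$.
\end{proof}

\section{Ancient solutions}\label{sec:series}

This section proves Theorem~\ref{thm:ancient}(iii). We need the following majorant lemma.

\begin{lemma}\label{lem:majorant}
Suppose that $C\ge1$ and that the numbers $A_n\ge0$, $n\ge1$, satisfy
\[
A_n\le C^n+\sum_{m=2}^nC^m\sum_{n_1+\dots+n_m=n}A_{n_1}\cdots A_{n_m}.
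\]
Then $A_n\le C_1^n$ for some $C_1$.
\end{lemma}

\begin{proof}
Choose $z\in(0,1/C)$ so small that $b=Cz/(1-Cz)$ satisfies $8C^2b\le1$. The sums $\Sigma_k=\sum_{n\le k}A_nz^n$ obey $\Sigma_k\le b+\sum_{m\ge2}(C\Sigma_{k-1})^m$. By induction $\Sigma_k\le2b\le1$. Take $C_1=1/z$.
\end{proof}

\subsection{Construction of the series}

Let $\lambda=\min\lambda_i$ and $\bar\lambda=\max\lambda_i$, and let all $\zeta_i$ have degree at most $\ell$. For one of our spaces $E$, a \emph{term of order} $n$ is a finite sum
\[
f(t)=\sum_{\mu,i}t^ie^{\mu t}f_{\mu,i},\qquad n\lambda\le\mu\le n\bar\lambda,\quad f_{\mu,i}\in\mathsf P_{n\ell}E .
\]
The powers of $t$ allow for resonances.

We seek $U=\sum_{n\ge1}U_n$, where $U_n=(\xi_n,j_n)$ is a term of order $n$ in $\cX$. Take $U_1=(\xi^{\rm lin},\Div\xi^{\rm lin})$. By Proposition~\ref{prop:modes}, it is a term of order one and $\cL(\partial_t)U_1=0$. For $n\ge2$, equation \eqref{eq:system} leads to
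\begin{equation}\label{eq:rec}
\begin{split}
\cL(\partial_t)U_n=F_n:={}&-\sum_{n_1+n_2=n}(\partial_t^2\xi_{n_1}^k\nabla\xi_{n_2}^k,\,0)\\
&+\sum_{m=2}^n\ \sum_{n_1+\dots+n_m=n}\cN_m(U_{n_1},\dots,U_{n_m}).
\end{split}
\end{equation}
If $U_1,\dots,U_{n-1}$ have been constructed, then $F_n$ is a term of order $n$ in $\cY$. Fix $n_0\ge2$ with $n_0\lambda\ge\mu_*$.

\emph{Low orders.} Let $2\le n<n_0$. For $f\in\mathsf P_{n\ell}\cY$ and $\mu>0$, a solution of $\cL(\partial_t)U=t^ie^{\mu t}f$ is
\[
U=\Res_{z=\mu}\frac{i!\,e^{zt}}{(z-\mu)^{i+1}}\,\cL(z)^{-1}f .
\]
By Proposition~\ref{prop:res}(ii), this is $e^{\mu t}$ times a polynomial in $t$ with coefficients in $\mathsf P_{n\ell}\cX$. Taking real parts, we obtain $U_2,\dots,U_{n_0-1}$ in turn. Choose $K_*\ge1$ so that $U_n$ has degree at most $K_*n$ in $t$ for all $n<n_0$.

\emph{High orders.} From now on, terms of order $n$ are required to have degree at most $K_*n$ in $t$. This property passes from $U_1,\dots,U_{n-1}$ to $F_n$. For a parameter $\kappa\ge K_*\max(1,2/\lambda)$, put
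\[
\|f\|_{E;\kappa}=\sum_{\mu,i}\kappa^i\|f_{\mu,i}\|_E .
\]
Multilinear estimates between the spaces $E$ carry over to these norms with the same constants. On terms of order $n$, differentiation of the polynomial factors has norm at most $K_*n/\kappa$. Hence $\partial_t$ is invertible on these terms, and
\begin{equation}\label{eq:dt}
\|\partial_t\|\le(\bar\lambda+1)n,\qquad\|\partial_t^{-1}\|\le\frac2{\lambda n}.
\end{equation}

Let $n\ge n_0$ and $n\lambda\le\mu\le n\bar\lambda$. For a polynomial $Z(t)=(\xi(t),j(t))$,
\[
\cL(\partial_t)(e^{\mu t}Z)=e^{\mu t}\bigl[\cL(\mu)Z+(2\mu\xi'+\xi'',\,0)\bigr].
\]
The norms with indices $\mu$ and $n$ are equivalent, uniformly in $n$. By Proposition~\ref{prop:res}(i), the map $\cL(\mu):\cX_n\to\cY_n$ has a uniformly bounded inverse. By \eqref{eq:gain}, the second term in the bracket has norm at most $CK_*/\kappa$ between the corresponding spaces of polynomials. Here $C$ does not depend on $n$ or $\kappa$. Fix $\kappa$ large. A Neumann series then solves \eqref{eq:rec} by a term of order $n$, with
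\[
\|U_n\|_{\cX_n;\kappa}\le C\|F_n\|_{\cY_n;\kappa}\qquad(n\ge n_0).
\]

\subsection{Convergence}

Put $A_n=\|U_n\|_{\cX_n;\kappa}$. Proposition~\ref{prop:multi} and \eqref{eq:dt} give
\[
A_n\le\sum_{m=2}^nC^m\sum_{n_1+\dots+n_m=n}A_{n_1}\cdots A_{n_m}\qquad(n\ge n_0).
\]
The factor $n_1^2$ produced by $\partial_t^2$ in \eqref{eq:rec} is absorbed by \eqref{eq:inertia}. Enlarge $C$ so that $A_n\le C^n$ for $n<n_0$. Lemma~\ref{lem:majorant} gives $A_n\le C_1^n$ for all $n$.

Since $\|\cdot\|_{\cX_1}\le n\|\cdot\|_{\cX_n}$, for $t\le-1$ and every $k$ we have
\begin{equation}\label{eq:conv}
\|\partial_t^kU_n(t)\|_{\cX_1}\le C(k)\,n^{k+1}\bigl(C_1|t|^{K_*}e^{\lambda t}\bigr)^n .
\end{equation}
Choose $T\le-1$ so negative that the last bracket is small for all $t\le T$. Then $\sum U_n$ and all its time derivatives converge absolutely and uniformly in $\cX$ on $(-\infty,T]$. Decrease $T$ so that $\sum\|U_n(t)\|_{\cX_1}$ lies within the radius of convergence of the series in \eqref{eq:system}, and $\|\nabla\xi\|_{L^\infty}<1$.

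By absolute convergence we may sum \eqref{eq:rec} over $n$ and rearrange. Thus $U$ satisfies \eqref{eq:system} and is a regular solution. Summing \eqref{eq:conv} over $n\ge2$ gives the bound $O(|t|^{2K_*}e^{2\lambda t})$, which proves \eqref{eq:asym}.

\subsection{Higher regularity}

Now assume $\mathrm{(E_\infty)}$. Call a formal series $\sum_{n\ge1}f_n$ of terms of order $n$ \emph{geometric in} $E$ if $\|f_n\|_{E;\kappa}\le C^n$ for some $C$. This property is preserved by $\partial_t^{\pm1}$, and by $\Omega$ acting on scalars, since these operators cost only a power of $n$. It is also preserved by equivariant analytic maps that vanish at $0$.

Let $\phi=\Phi(\xi)-V_0$, regarded as a formal series. We claim that for every $M\ge1$,
\begin{equation}\label{eq:claim}
\xi\text{ and }\phi\text{ are geometric in }H^{s,M},\qquad j\text{ is geometric in }H^{s-1,M+1}.
\end{equation}
The case $M=1$ has just been proved. Assume \eqref{eq:claim} for $M$, and put
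\[
\tau=w\sum_{m\ge1}\Theta_mj^m,\qquad \vartheta=\sum_{m\ge1}h_mj^m .
\]
By Lemma~\ref{lem:coeff}, $\tau/w$ and $\vartheta$ are geometric in $H^{s-1,M+1}$. So are
\[
\tau\nabla S_0=\frac{wS_0'}r\,\frac\tau w\,x,\qquad
\nabla\tau\times\nabla S_0=-\frac{wS_0'}r\,\Omega\Bigl(\frac\tau w\Bigr).
\]
By \eqref{eq:rec} and \eqref{eq:poisson}, the following identities hold order by order:
\begin{align}
\Div\xi&=j-Q_2(\xi,\xi)-Q_3(\xi,\xi,\xi),\label{eq:b1}\\
\curl\xi&=\partial_t^{-2}\bigl(\nabla\tau\times\nabla S_0-\nabla\xi_{tt}^k\times\nabla\xi^k\bigr),\label{eq:b2}\\
\Delta\phi&=-\Div\bigl((G-I)(\bg+\nabla\phi)\bigr),\label{eq:b3}\\
\nabla(w\vartheta)&=\tau\nabla S_0-\xi_{tt}-\xi_{tt}^k\nabla\xi^k-\nabla\phi .\label{eq:b4}
\end{align}

Apply Lemma~\ref{lem:spaces}(v) to \eqref{eq:b1} and \eqref{eq:b2}, using \eqref{eq:dt}. By induction on $n$, the numbers $A_n=\|\xi_n\|_{H^{s,M+1};\kappa}$ are finite, and
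\[
A_n\le C^n+C\sum_{n_1+n_2=n}A_{n_1}A_{n_2}+C\sum_{n_1+n_2+n_3=n}A_{n_1}A_{n_2}A_{n_3}.
\]
By Lemma~\ref{lem:majorant}, $\xi$ is geometric in $H^{s,M+1}$. Hence $G-I=\sum G_n$ is geometric in $H^{s-1,M+1}$.

Next apply Lemma~\ref{lem:spaces}(v) to \eqref{eq:b3}. The numbers $\|\phi_n\|_{H^{s,M+1};\kappa}+\|G_n\|_{H^{s-1,M+1};\kappa}$ satisfy the same inequality. So $\phi$ is geometric in $H^{s,M+1}$.

Now \eqref{eq:b4} and Lemma~\ref{lem:spaces}(i) show that $w\vartheta$ is geometric in $H^{s,M+1}$, and so $\vartheta$ is geometric in $H^{s-1,M+2}$. Finally,
\[
j=a^{-1}\Bigl(\sum_{m\ge2}h_mj^m-\vartheta\Bigr).
\]
Lemma~\ref{lem:majorant}, applied in the algebra $H^{s-1,M+2}$, shows that $j$ is geometric there. This proves \eqref{eq:claim} for all $M$.

Consequently \eqref{eq:conv} holds in $H^{s,M}\times H^{s-1,M+1}$, with constants depending on $M$. In particular $\xi^{\rm lin}(t)\in H^{s,M}$, the series converges in this space for $t\le T_M$, and \eqref{eq:asym} holds in $\|\cdot\|_{s,M}$. The proof of Theorem~\ref{thm:ancient} is complete.\qed

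\section{Nonlinear Schwarzschild instability}\label{sec:inst}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
If $\mathfrak q$ takes a negative value, then $\Lambda>0$. By Theorem~\ref{thm:ancient}(i), there is a growing mode $\zeta$ whose rate $\lambda$ is as close to $\Lambda$ as we wish. Let $\xi$ be the solution given by Theorem~\ref{thm:ancient}(iii) for $\xi^{\rm lin}=e^{\lambda t}\zeta$. We show that both infima in \eqref{eq:escape} are positive for all sufficiently negative $t$.

Constants lie in $\Ker L$, so $\int\rho_0\zeta\ud x=0$. Hence, as $t\to-\infty$,
\[
\inf_v\int\rho|u-v|^2\ud x=\inf_v\int_B\rho_0|\xi_t-v|^2\ud x=e^{2\lambda t}\bigl(\lambda^2\|\zeta\|_Y^2+o(1)\bigr).
\]

Next, $\Div(\rho_0\zeta)\not\equiv0$. Otherwise $V_\zeta=0$, and \eqref{eq:euler} gives $\lambda^2\rho_0\zeta=-\nabla(\rho_0p_\zeta)$. Then $\rho_0p_\zeta$ is harmonic in $B$ and vanishes on $\partial B$, which forces $\zeta=0$.

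Suppose that $\rho(t_n)=\rho_0(\cdot-y_n)$ along a sequence $t_n\to-\infty$. Comparing first moments gives
\[
y_n\int\rho_0\ud x=\int\rho_0\xi(t_n)\ud x=o(e^{\lambda t_n}).
\]
So for every $\varphi\in C_c^\infty(\R^3)$,
\[
0=\int_B\rho_0\bigl[\varphi(x+\xi(t_n))-\varphi(x+y_n)\bigr]\ud x
=e^{\lambda t_n}\Bigl(\int_B\rho_0\zeta\cdot\nabla\varphi\ud x+o(1)\Bigr).
\]
This contradicts $\Div(\rho_0\zeta)\not\equiv0$. Thus $\rho(t)$ is not a translate of $\rho_0$ when $t$ is sufficiently negative. The function $y\mapsto\|\rho(t,\cdot+y)-\rho_0\|_{L^1}$ is then positive and continuous, and it equals twice the mass for large $|y|$. Its infimum is therefore positive.

Fix such a time $T_0$, and let $c_0$ be the smaller of the two infima at $T_0$. The time translate
\[
\xi^\delta(t)=\xi(t+\lambda^{-1}\log\delta),\qquad0\le t\le T_\delta,
\]
is a regular solution with $\xi^\delta(T_\delta)=\xi(T_0)$ and $\xi^\delta_t(T_\delta)=\xi_t(T_0)$. So it satisfies \eqref{eq:escape}. By \eqref{eq:asym}, its initial data are $\delta(\zeta,\lambda\zeta)+o(\delta)$ in $H^{s,1}$, which gives \eqref{eq:small}. Under $\mathrm{(E_\infty)}$ the same is true in every $H^{s,m}$. The inequality $\Lambda^2\ge\sup(-N^2)$ follows from Theorem~\ref{thm:ancient}(ii).
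\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $N^2<0$ somewhere, then Theorem~\ref{thm:ancient}(ii) gives a growing mode $\zeta$, and $\mathfrak q[\zeta]<0$. Theorem~\ref{thm:linear} applies.
\end{proof}

The same result makes the radial instability criterion of Lin, Wang and Zhu nonlinear.

\begin{corollary}
Assume $\mathrm{(P)}$, $\mathrm{(E)}$ and the Schwarzschild-stable hypotheses of \cite[Theorem~1.1]{LWZ}. If the reduced density form $\mathcal Q_0$ of that theorem takes a negative value on a radial perturbation of zero mass, then the conclusions of Theorem~\ref{thm:main} hold. In particular, they hold beyond the mass maximum of the fixed-entropy family of \cite[Theorem~1.2(ii)]{LWZ}, provided its pressure law satisfies $\mathrm{(P)}$.
\end{corollary}

\begin{proof}
Let $\sigma$ be such a perturbation, and put
\[
v=-\frac{e_r}{r^2\rho_0}\int_0^r\sigma(y)y^2\ud y .
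\]
Then $\Div(\rho_0v)=-\sigma$. By \cite[Lemma~5.2]{LWZ}, $v\in Y$ and $\int(c^2/\rho_0)\sigma^2\ud x<\infty$, so $v\in\cV$. Substituting \eqref{eq:A} into \eqref{eq:q} gives $\mathfrak q[v]=\mathcal Q_0[\sigma]<0$, and Theorem~\ref{thm:linear} applies. The fixed-entropy family satisfies $\mathrm{(E)}$ by Remark~\ref{rem:examples}. By the cited theorems, its constrained form has one negative direction beyond the mass maximum.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CFL} X. Cabr\'e, E. Fontich and R. de la Llave, \emph{The parameterization method for invariant manifolds I}, Indiana Univ. Math. J. 52 (2003), 283--328.

\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012), 515--616.

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.

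\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{GL} X. Gu and Z. Lei, \emph{Local well-posedness of the three dimensional compressible Euler--Poisson equations with physical vacuum}, J. Math. Pures Appl. 105 (2016), 662--723.

\bibitem{GS} Y. Guo and W. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995), 861--894.

\bibitem{HG} H. J. Hwang and Y. Guo, \emph{On the dynamical Rayleigh--Taylor instability}, Arch. Ration. Mech. Anal. 167 (2003), 235--253.

\bibitem{Jang} J. Jang, \emph{Nonlinear instability theory of Lane--Emden stars}, Comm. Pure Appl. Math. 67 (2014), 1418--1465.

\bibitem{JM} J. Jang and N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015), 61--111.

\bibitem{JT} J. Jang and I. Tice, \emph{Instability theory of the Navier--Stokes--Poisson equations}, Anal. PDE 6 (2013), 1121--1181.

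\bibitem{Jiang} F. Jiang, \emph{Nonlinear thermal instability in compressible viscous flows without heat conductivity}, arXiv:1403.5016.

\bibitem{Leb65} N. R. Lebovitz, \emph{On Schwarzschild's criterion for the stability of gaseous masses}, Astrophys. J. 142 (1965), 229--242.

\bibitem{Leb66} N. R. Lebovitz, \emph{On the necessity of Schwarzschild's criterion for stability}, Astrophys. J. 146 (1966), 946--949.

\bibitem{LWal} P. Ledoux and T. Walraven, \emph{Variable stars}, Handbuch der Physik 51, Springer, 1958, 353--604.

\bibitem{LWZ} Z. Lin, Y. Wang and H. Zhu, \emph{Stability of non-isentropic gaseous stars}, arXiv:2609.14250.

\bibitem{LW} Z. Lin and X. Wu, \emph{On the nonlinear instability of nonrotating stars}, arXiv:2608.08335.

\bibitem{LZ} Z. Lin and C. Zeng, \emph{Unstable manifolds of Euler equations}, Comm. Pure Appl. Math. 66 (2013), 1803--1836.

\bibitem{LL} S. Liu and T. Luo, \emph{Physical vacuum problems for the full compressible Euler equations: low-regularity Hadamard-style local well-posedness}, arXiv:2411.17153.

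\bibitem{Mak} T. Makino, \emph{On linear adiabatic perturbations of spherically symmetric gaseous stars governed by the Euler--Poisson equations}, Kyoto J. Math. 63 (2023), 353--420.

\bibitem{Sch} K. Schwarzschild, \emph{\"Uber das Gleichgewicht der Sonnenatmosph\"are}, Nachr. Ges. Wiss. G\"ottingen Math.-Phys. Kl. (1906), 41--53.

\bibitem{SZ} J. Shatah and C. Zeng, \emph{Invariant manifolds for capillary waves and a class of quasilinear PDEs}, arXiv:2602.17844.

\bibitem{Tay} M. E. Taylor, \emph{Partial Differential Equations I and III}, 2nd ed., Springer, 2011.

\bibitem{ZF} V. Zheligovsky and U. Frisch, \emph{Time-analyticity of Lagrangian particle trajectories in ideal fluid flow}, J. Fluid Mech. 749 (2014), 404--430.

\end{thebibliography}

\end{document}
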